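\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\F}{\mathfrak F}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\st}[2]{\par\medskip\noindent{\bf #1.} {\it #2}\par\medskip}
\newcommand{\rk}[1]{\par\medskip\noindent{\bf Remark #1.} }
\newcommand{\pf}{\noindent{\it Proof.} }

\begin{document}

\title{\bf On the closure of classes of space mappings\\ with finite distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the closure problem for homeomorphisms in $\R^3$ with restrictions on the ratios of the singular values of the derivative. Such a class is closed under locally uniform convergence if and only if the corresponding set of matrices is rank-one convex. Thus Morrey's question has a positive answer for conformally invariant constraints in three-space. We obtain this from a pointwise convergence theorem for homeomorphisms of finite distortion with $K_f\le Q\in L^r_{\rm loc}$, $r>2$. As an application, we solve in $\R^3$ the Gehring--Iwaniec problem on the linear dilatation. The best bound $h$ for limits of mappings with linear dilatation at most $M$ is given by
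$$\sqrt h+\frac1{\sqrt h}=1+\max_{c>0}\frac{c(M+c)}{1+Mc^3}.$$
In particular, $h/M$ is unbounded, contrary to a conjecture of Hashemi and Martin. For every $n\ge3$ we describe the closed classes up to a constant depending only on $n$, and we show that the sharp order of $h$ is $M^{2-2/n}$.
\end{abstract}

\tableofcontents

\section{Introduction}

To prove that a class of mappings is compact, one has to show that it is normal and that it is closed. Normality is well understood in space. Kovtonyuk, Ryazanov, Salimov and Sevost'yanov established it in \cite{KRSS}, Section 10, for wide classes of homeomorphisms with finite distortion in the Orlicz--Sobolev spaces; see also \cite{MRSY}. The present paper is devoted to closedness, that is, to the question which restrictions on the distortion pass to the limit mappings. For the plane, see \cite{St} and \cite{Ry}.

Throughout, $D$ is a domain in $\R^n$, $n\ge3$. A homeomorphism $f$ of $D$ into $\R^n$ has {\bf finite distortion} if $f\in W^{1,1}_{\rm loc}$ and $\|f'(x)\|^n\le K(x)J_f(x)$ a.e.\ for a finite function $K\ge1$. The least such function is denoted by $K_f$.

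Let $F$ be an $n\times n$ matrix with $\det F>0$ and singular values $\lambda_1\ge\dots\ge\lambda_n$. Its {\bf characteristic} is the vector $\ell(F)$ with the coordinates $\ell_i=\log\lambda_i-\frac1n\log\det F$. We set
$$s_k(F)=\ell_1+\dots+\ell_k,\qquad k=1,\dots,n-1 .$$
The outer and inner dilatations of $F$ are $e^{ns_1}$ and $e^{ns_{n-1}}$, and its {\bf linear dilatation} is $H(F)=\lambda_1/\lambda_n=e^{s_1+s_{n-1}}$. Two matrices $F$ and $G$ have the same characteristic exactly when $G=cRFS$ with $c>0$ and $R,S\in SO(n)$. We then call them {\bf equivalent}. A set of matrices with positive determinants is {\bf invariant} if it is a union of equivalence classes.

A {\bf constraint} is an invariant set $\K$ whose characteristics form a nonempty compact set. We denote by $\F_\K$ the class of all homeomorphisms $f$ of $D$ into $\R^n$ in $W^{1,1}_{\rm loc}$ with $f'(x)\in\K\cup\{0\}$ a.e. A bound on any of the usual dilatations defines a class of this kind. The class is {\bf closed} if it contains every homeomorphism that is a locally uniform limit of its members.

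A segment $[A,B]$ of matrices is a {\bf rank-one segment} if ${\rm rank}(A-B)\le1$. A set is {\bf rank-one convex} if it contains every rank-one segment whose ends it contains. This property of $\K$ is necessary for $\F_\K$ to be closed. Whether it is sufficient is the form that Morrey's question \cite{Mo} takes in the mapping theory. For general variational integrals in three-space the answer is negative, by \v Sver\'ak \cite{Sv}.

Bounds on the outer and inner dilatations, and more generally on each $s_k$, do pass to the limit; see \cite{Va}, \cite{GMRV}, \cite{GI} and \cite{IM}. The same was long believed for the linear dilatation, until Iwaniec \cite{Iw} gave a counterexample. Let $h_n(M)$ be the least number such that $H(f')\le h_n(M)$ a.e.\ for every homeomorphic limit $f$ of quasiconformal mappings with $H(f_j')\le M$ a.e. Gehring and Iwaniec \cite{GI} proved that
$$h_n(M)\le\Big(\frac{M+M^{n-1}}2\Big)^{2/n},$$
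which left open how large the jump really is. Hashemi and Martin \cite{HM} obtained jumps by any factor less than $\sqrt2$ and conjectured that $\sqrt2$ cannot be exceeded.

We prove the following.
\begin{itemize}
\item In $\R^3$ the class $\F_\K$ is closed if and only if $\K$ is rank-one convex (Theorem 6.2). For arbitrary constraints, which may depend on the point and need not be uniformly bounded, the derivative of the limit lies in an explicit hull (Theorem 6.1).
\item The number $h_3(M)$ is given by the formula in the abstract (Theorem 7.1).
\item In every dimension, a closed class is determined up to a dimensional constant by the $n-1$ numbers $\max_\K s_k$ (Theorem 8.1). Moreover, $h_n(M)$ is comparable to $M^{2-2/n}$ (Corollary 8.1).
\end{itemize}
We do not obtain an exact criterion for $n\ge4$, and we do not treat integral constraints.

The closest earlier results known to us belong to the calculus of variations. Cardaliaguet and Tahraoui \cite{CT} related rank-one convexity and polyconvexity for compact isotropic sets of $2\times2$ matrices. For the hulls of such sets, and of isotropic sets of $3\times3$ matrices with determinant one, see \cite{CDDMO} and \cite{Do}. For conformally invariant energies in the plane, see \cite{MGN}. The general plan of matching rank-one segments with separating null Lagrangians comes from these works. In our problem the sets are unbounded cones, and the decisive segments have nonconstant determinant. A separating function must therefore work at all scales at once. Sections 3 and 4 identify these segments and construct such functions.

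\section{Preliminaries}

We write $F\prec G$ if $s_k(F)\le s_k(G)$ for all $k$. A {\bf transfer} of size $t$ from a coordinate $x_i$ of a vector to a coordinate $x_j$, where $0\le t\le(x_i-x_j)/2$, replaces them by $x_i-t$ and $x_j+t$. The first two statements are well known, cf.\ \cite{Do}.

\st{Proposition 2.1}{If an invariant rank-one convex set contains $G$, then it contains every $F\prec G$.}

Indeed, $\ell(F)$ is obtained from $\ell(G)$ by finitely many transfers and permutations, see \cite{HLP}, Section 2.19. For a single transfer, note that $\diag(x,y)$, $x\ge y>0$, is the midpoint of the rank-one segment with the ends $\left(\begin{smallmatrix}x&\pm\tau\\0&y\end{smallmatrix}\right)$. The singular values of the ends have the product $xy$ and, for a suitable $\tau$, any prescribed ratio not less than $x/y$.

\st{Proposition 2.2}{{\rm(a)} Let $F$ lie on a rank-one segment $[A,B]$ with $\det A>0$ and $\det B>0$. Then $x\mapsto Fx$ is a uniform limit of piecewise affine homeomorphisms of $\R^n$ whose derivatives take only the values $A$ and $B$.

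{\rm(b)} Let $U$ be an open invariant set on which $H$ is bounded, and let $F$ belong to the smallest rank-one convex set containing $U$. Then $x\mapsto Fx$ is a uniform limit of Lipschitz homeomorphisms of $\R^n$ with derivatives in $U$ a.e.}

For (a), write $A-B=w\otimes v$ and $F=tA+(1-t)B$. Take $f_j(x)=Fx+j^{-1}\psi(j\,v\cdot x)w$, where $\psi$ is Lipschitz and $1$-periodic, with $\psi'=1-t$ on $(0,t)$ and $\psi'=-t$ on $(t,1)$. The mapping $F^{-1}f_j$ takes each line parallel to $F^{-1}w$ increasingly onto itself, so $f_j$ is a homeomorphism.

For (b), note that $F$ is obtained from finitely many points of $U$. By Theorem 3.1 in \cite{MS}, there is a Lipschitz mapping of the unit cube with derivative in $U$ a.e.\ and with the boundary values $Fx$. Extend its difference from $Fx$ periodically. The resulting mapping is quasiregular, proper and of degree one, so it is a homeomorphism by Reshetnyak's theorem \cite{Re}. It remains to rescale it.

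\medskip
A {\bf null Lagrangian} is an affine combination $L$ of the minors of a matrix. It is affine on every rank-one segment. We call $L$ {\bf admissible} if its constant term and its coefficient of the determinant are both negative. The set
$$\cN(L)=\{G:\ \det G>0,\ \ L\le0\ \text{at all matrices equivalent to }G\}$$
is invariant and rank-one convex. For $n=3$ the admissible null Lagrangians are
\begin{equation}\label{L}
L(G)=\langle U,G\rangle+\langle V,\cof G\rangle-\gamma\det G-\delta,\qquad\gamma,\delta>0 .
\end{equation}

\rk{2.1} If $L$ has the form (\ref{L}), then so has $G\mapsto\det G\cdot L(G^{-1})$. The inversion of matrices also preserves equivalence, the relation $\prec$, and the rank of a difference.

\medskip
The next fact is due to Mielke \cite{Mi}. We include a short proof.

\st{Proposition 2.3}{Let $U$ and $V$ in {\rm(\ref{L})} be diagonal and let $\det G>0$. Then the maximum of $L(RGS^T)$ over $R,S\in SO(3)$ is attained at a diagonal matrix.}

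\pf We may assume that $G=\diag(\nu)$. Identify $\R^4$ with the quaternions, with the imaginary units $e_1,e_2,e_3$. To a $3\times3$ matrix $W$ assign the operator $\widehat Wx=-\sum W_{ij}e_ixe_j$. If $w$ is the diagonal of $W$, then the diagonal of $\widehat W$ is
$$d(w)=(w_1+w_2+w_3,\ w_1-w_2-w_3,\ -w_1+w_2-w_3,\ -w_1-w_2+w_3),$$
and $\widehat W$ is diagonal whenever $W$ is. Let $R$ and $S$ be the conjugations by unit quaternions $u$ and $v$, and put $Tx=ux\bar v$. Then $RWS^T$ corresponds to $T\widehat WT^{-1}$. Hence, for $W=\diag(w)$, the diagonal $w'$ of $RWS^T$ satisfies $d(w')=(T_{kl}^2)\,d(w)$.

By Birkhoff's theorem, the doubly stochastic matrix $(T_{kl}^2)$ is a convex combination of permutation matrices. The permutations of the entries of $d(w)$ correspond to the maps $\pi$ that permute the entries of $w$ and change an even number of signs. Thus $w'=\sum t_\pi\,\pi w$, with convex weights $t_\pi$ depending only on $R$ and $S$. We apply this to $G$ and to $\cof G$. Since $\cof(RGS^T)=R(\cof G)S^T$ and the maps $\pi$ commute with taking cofactors, we obtain $L(RGS^T)=\sum t_\pi L(\diag(\pi\nu))$. \hfill$\square$

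\section{On some rank-one segments}

In Sections 3--5 we have $n=3$. For a matrix $F$ with $\det F>0$ we set
$$X=\lambda_1-\lambda_2+\lambda_3,\qquad Y=\lambda_1\lambda_2+\lambda_2\lambda_3-\lambda_1\lambda_3,\qquad Z=\lambda_1\lambda_2\lambda_3,$$
$$P_F(z)=(z-\lambda_1)(z+\lambda_2)(z-\lambda_3)=z^3-Xz^2-Yz+Z .$$
The polynomial $P_F$ determines the singular values of $F$.

Let $a\ge p>q\ge b>0$. A {\bf segment of type} $(a,p,q,b)$ is a rank-one segment $[A,B]$ of symmetric matrices such that $-A$ has the eigenvalues $a,q,-q$ and $-B$ has the eigenvalues $p,b,-p$. Thus
$$P_A(z)=(z-a)(z^2-q^2),\qquad P_B(z)=(z-b)(z^2-p^2).$$
We write $G_t=tA+(1-t)B$ for $0\le t\le1$.

\st{Lemma 3.1}{Segments of every type exist. On such a segment, $-G_t$ has the eigenvalues $\lambda_1(G_t)$, $\lambda_3(G_t)$, $-\lambda_2(G_t)$, which are nondecreasing in $t$, and
$$P_{G_t}=tP_A+(1-t)P_B.$$
If $a=p$, then $A$ and $B$ have a common eigenvector with the eigenvalue $-p$.}

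\pf Let $-B=\diag(z_1,z_2,z_3)=\diag(p,b,-p)$. The characteristic polynomial of $-B+v\otimes v$ is monic and takes the value $-v_i^2P_B'(z_i)$ at $z_i$. So it equals $P_A$ if and only if $v_i^2=-P_A(z_i)/P_B'(z_i)$ for $i=1,2,3$. These three numbers are nonnegative, which proves the existence. Since $\tr(B-A)=a-b>0$, every segment of the given type has this form in a suitable orthonormal basis. If $a=p$, then $v_1=0$, which gives the common eigenvector.

The eigenvalues of $-G_t=-B+t\,v\otimes v$ are nondecreasing in $t$. Hence they lie in $[p,a]$, $[b,q]$ and $[-p,-q]$, and so they equal $\lambda_1$, $\lambda_3$ and $-\lambda_2$. Consequently $P_{G_t}(z)=\det(zI+G_t)$, and this is affine in $t$. \hfill$\square$

\medskip
Put
$$\Lambda=\frac{4p^2q^2(a-b)^2}{ab\,(p^2-q^2)^2}.$$
We call a segment of type $(a,p,q,b)$ {\bf extremal} in each of the following cases:
\begin{itemize}
\item[(I)] $\Lambda=1$;
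\item[(II)] $\Lambda\ge1$, $a=p$ and $pb\ge q^2$;
\item[(III)] $\Lambda\ge1$, $b=q$ and $aq\le p^2$.
\end{itemize}
The segment $[B^{-1},A^{-1}]$ has the type $(1/b,1/q,1/p,1/a)$ and the same $\Lambda$. So the inversion interchanges (II) and (III).

\st{Lemma 3.2}{Let $\det F>0$ and $\lambda_1(F)>\lambda_2(F)>\lambda_3(F)$. There is an arc $\Gamma$ of parameters $(a,p,q,b,t)$, $0<t<1$, such that each of the corresponding segments is extremal and $P_{G_t}=P_F$. At one end of $\Gamma$ we have $F\prec G_\tau$ for all $\tau\le t$. At the other end we have $F\prec G_\tau$ for all $\tau\ge t$.}

\pf For $F$ we have $0<X<\lambda_1$, $\lambda_2\lambda_3<Y<\lambda_1\lambda_2$, and
$$W:=XY-Z=(\lambda_1-\lambda_2)(\lambda_2-\lambda_3)(\lambda_1+\lambda_3)>0 .$$
On the rectangle $\sqrt{\lambda_1\lambda_2}\le p\le\lambda_1$, $\lambda_3\le q\le\sqrt{\lambda_2\lambda_3}$ define
\begin{equation}\label{abt}
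a=\frac{p^2X-Z}{p^2-Y},\qquad b=\frac{Z-q^2X}{Y-q^2},\qquad t=\frac{p^2-Y}{p^2-q^2}.
\end{equation}
Then $0<t<1$ and $b>0$. Since $P_F\le0$ on $[\lambda_3,\lambda_1]$,
$$a-p=\frac{-P_F(p)}{p^2-Y}\ge0,\qquad q-b=\frac{-P_F(q)}{Y-q^2}\ge0 .$$
A comparison of coefficients gives $tP_A+(1-t)P_B=P_F$.

Further, $a=X+W/(p^2-Y)$ decreases in $p$, and $b=X-W/(Y-q^2)$ decreases in $q$. These two formulas also give
$$\Lambda=\frac{2W}{(X-Z/p^2)(p^2-Y)}\cdot\frac{2W}{(Z/q^2-X)(Y-q^2)} .$$
Thus $\Lambda$ strictly decreases in $p$ and strictly increases in $q$. Consider three corners $(p,q)$ of the rectangle:
\begin{itemize}
\item at $c_1=(\lambda_1,\sqrt{\lambda_2\lambda_3})$ we have $a=p$, $b=q^2/p$ and $\Lambda=4$;
\item at $c_2=(\sqrt{\lambda_1\lambda_2},\lambda_3)$ we have $a=p^2/q$, $b=q$ and $\Lambda=4$;
\item at $(\lambda_1,\lambda_3)$ we have $a=p$, $b=q$ and $\Lambda=4pq/(p+q)^2<1$.
\end{itemize}
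Hence $\{\Lambda=1\}$ is an arc joining the side $p=\lambda_1$ with the side $q=\lambda_3$. Let $\Gamma$ go from $c_1$ along the first side to this arc, then along the arc, and then along the second side to $c_2$. On the first part, $\Lambda\ge1$, $a=p$ and $pb\ge\lambda_2\lambda_3\ge q^2$. On the last part, $\Lambda\ge1$, $b=q$ and $aq\le\lambda_1\lambda_2\le p^2$. So all the segments are extremal.

At $c_1$ the quantities $\det G_\tau$ and $\lambda_1(G_\tau)$ are constant, while $\lambda_3(G_\tau)$ is nondecreasing. Hence $F\prec G_\tau$ for $\tau\le t$. At $c_2$ the quantities $\det G_\tau$ and $\lambda_3(G_\tau)$ are constant, while $\lambda_1(G_\tau)$ is nondecreasing. Hence $F\prec G_\tau$ for $\tau\ge t$. \hfill$\square$

\section{Null Lagrangians of extremal segments}

All exact results of the paper rest on the next lemma.

\st{Lemma 4.1}{For every extremal segment $[A,B]$ there is an admissible null Lagrangian $L$ such that $L=0$ on $[A,B]$ and $A,B\in\cN(L)$.}

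\pf By Remark 2.1 it is enough to treat the cases (I) and (II). We look for $L$ in the form
\begin{equation}\label{form}
L(G)=-\alpha\tr G-\beta\tr\cof G-\eta\,G_{11}-\gamma\det G-\delta .
\end{equation}
If $\sigma_1,\sigma_2,\sigma_3$ are the elementary symmetric functions of a triple $\nu$, then
$$L[\nu]:=L(-\diag(\nu))=\alpha\sigma_1-\beta\sigma_2+\eta\nu_1+\gamma\sigma_3-\delta .$$
By Proposition 2.3, we have $A,B\in\cN(L)$ provided that $L[\nu]\le0$ for all $c>0$ and all rearrangements $\nu$ of the triples
\begin{align}
&c\,(a,-q,q),&&c\,(p,-p,b),\label{t1}\\
&c\,(q,q,-a),&&c\,(p,p,-b),\label{t2}\\
&c\,(-a,-q,-q),&&c\,(-p,-p,-b).\label{t3}
\end{align}
The coefficients will be chosen so that
\begin{equation}\label{dbl}
\begin{aligned}
L[c(a,-q,q)]&=-(c-1)^2(\gamma aq^2c+\delta),\\
L[c(p,-p,b)]&=-(c-1)^2(\gamma bp^2c+\delta).
\end{aligned}
\end{equation}

{\it Case} (I). The equality $\Lambda=1$ allows us to define
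$$z=\frac{p^2-q^2}{2(a-b)}=\frac{pq}{\sqrt{ab}} .$$
Put
\begin{equation}\label{coef}
\eta=0,\quad\beta=2(bp^2-aq^2),\quad\alpha=\beta z,\quad\gamma=p^2-q^2,\quad\delta=2p^2q^2(a-b).
\end{equation}
The equality $\Lambda=1$ also reads $\sqrt{a/b}-\sqrt{b/a}=\frac12(p/q-q/p)$. Hence $\sqrt{a/b}<p/q$, and so $\beta>0$. Using $\gamma=2z(a-b)$ and $\delta=zab\gamma$, we find that
$$\alpha a=2\delta-\gamma aq^2,\qquad\beta q^2=2\gamma aq^2-\delta,$$
$$\alpha b=2\delta-\gamma bp^2,\qquad\beta p^2=2\gamma bp^2-\delta .$$
These identities are equivalent to (\ref{dbl}). Thus $L\le0$ on the triples (\ref{t1}), and $L(A)=L(B)=0$.

For the other triples we write
$$L[\nu]=-\frac\beta z\prod_{i=1}^3(z-\nu_i)-\Big(\gamma-\frac\beta z\Big)|\sigma_3|-(\delta-\beta z^2).$$
For the triples (\ref{t2}) and (\ref{t3}) the product is a square times a positive number. Moreover,
$$z\gamma-\beta=2q^2\,\frac{a^2-p^2}a+2p^2\,\frac{q^2-b^2}b\ge0,$$
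$$\delta-\beta z^2=2p^2q^2\Big(\frac{a^2-p^2}a+\frac{q^2-b^2}b\Big)\ge0 .$$
So $L\le0$ on these triples as well.

{\it Case} (II). After a scaling and a rotation of the basis, we may assume by Lemma 3.1 that $a=p=1$ and $Ae_1=Be_1=-e_1$. Put $\theta=(b-q^2)/(1-b)$. Then $0\le\theta\le q<1$ and
$$b=\frac{q^2+\theta}{1+\theta},\qquad1-b=\frac{1-q^2}{1+\theta},\qquad\Lambda=\frac{4q^2}{(1+\theta)(q^2+\theta)} .$$
Take
$$\alpha=\theta(1+\theta),\quad\beta=2\theta,\quad\gamma=1+\theta,\quad\delta=2q^2,\quad\eta=q^2(3-\theta)-\theta(1+\theta).$$
The condition $\Lambda\ge1$ means that $\eta\ge0$. Substitution gives (\ref{dbl}), whence $L(A)=L(B)=0$. Clearly $L<0$ on the triples (\ref{t3}). Since $\eta\ge0$, among the rearrangements of a triple it suffices to consider those with the largest entry first, as written in (\ref{t1}) and (\ref{t2}).

It remains to treat (\ref{t2}). Passing from (\ref{t1}) to (\ref{t2}) adds to $L$, respectively,
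$$c(1-q)(2\beta qc-2\alpha-\eta)\qquad\text{and}\qquad2c(1-b)(\alpha-\beta c).$$
In view of (\ref{dbl}), we have to show that for all $c>0$
\begin{align}
c\,\frac{1-q}q\Big(4\theta c-\frac{\theta(1+\theta)}q-q(3-\theta)\Big)&\le(c-1)^2\big((1+\theta)c+2\big),\label{i1}\\
2\theta c\,\frac{1-q^2}{1+\theta}\,(1+\theta-2c)&\le(c-1)^2\big((q^2+\theta)c+2q^2\big).\label{i2}
\end{align}
This is evident for $\theta=0$. Fix $\theta\in(0,1)$ and define $q_0>0$ by $q_0^2=\theta(1+\theta)/(3-\theta)$. Then $\theta\le q_0\le q$.

Replace $q$ by $q_0$ and $b$ by $b_0=(q_0^2+\theta)/(1+\theta)\le q_0$. We obtain a type with $\Lambda=1$ and $\eta=0$. For this type the coefficients above, multiplied by $(1-q_0^2)/(1+\theta)$, coincide with (\ref{coef}). By Case (I), the inequalities (\ref{i1}) and (\ref{i2}) hold with $q_0$ in place of $q$.

Now let $q$ increase from $q_0$. The right-hand sides do not decrease. The function $\theta(1+\theta)/q+q(3-\theta)$ increases for $q\ge q_0$, so the positive parts of the left-hand sides do not increase. Hence both inequalities persist. \hfill$\square$

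\section{The hull of a constraint}

Given a constraint $\K$, let $\K^\downarrow$ be the set of all $F$ such that $F\prec G$ for some $G\in\K$. This is again a constraint. The {\bf hull} $\K^*$ is the union of all rank-one segments with both ends in $\K^\downarrow$. By Proposition 2.1, every invariant rank-one convex set containing $\K$ contains $\K^*$.

\st{Theorem 5.1}{Let $\K$ be a constraint in dimension three, and let $F\notin\K^*\cup\{0\}$ and $\det F\ge0$. Then there is an admissible null Lagrangian $L$ with rational coefficients such that $L\le0$ on $\K^*\cup\{0\}$ and $L(F)>0$.}

\pf It suffices to find an admissible $L$ with
\begin{equation}\label{sep}
L<0\ \text{ on }\K^\downarrow,\qquad L(F)\ge0 .
\end{equation}
Indeed, $\K^\downarrow\cup\{0\}$ is a closed cone on which $\det G\ge{\rm const}\,\|G\|^3$. So (\ref{sep}) gives $L\le-\varepsilon(1+\|G\|^3)$ on this cone for some $\varepsilon>0$. Every null Lagrangian whose coefficients are close enough to those of $L+\varepsilon/2$ is then admissible, positive at $F$ and negative on $\K^\downarrow\cup\{0\}$. Being affine on rank-one segments, it is negative on $\K^*$ too.

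Suppose first that $\det F=0$ or $\lambda_2(F)=\lambda_3(F)$. Let $K$ be the maximum of $\|G\|^3/\det G$ on $\K^\downarrow$. Then $\|F\|^3>K\det F$. This is clear if $\det F=0$. Otherwise $s_2(F)=s_1(F)/2$, while always $s_2(G)\ge s_1(G)/2$, so that $s_1(F)\le s_1(G)$ would imply $F\prec G$. Choose $K'>K$ with $\|F\|^3\ge K'\det F$, and unit vectors $\xi,\zeta$ with $\langle F\xi,\zeta\rangle=\|F\|$. Since $3x-x^3\le2$ for $x\ge0$, the function
$$L(G)=3\,\frac{\langle G\xi,\zeta\rangle}{\|F\|}-K'\,\frac{\det G}{\|F\|^3}-2$$
satisfies (\ref{sep}). The case where $\det F>0$ and $\lambda_1(F)=\lambda_2(F)$ follows by Remark 2.1.

Now let $\lambda_1(F)>\lambda_2(F)>\lambda_3(F)>0$, and take the arc $\Gamma$ from Lemma 3.2. Let $\Gamma_+$ be the set of its points for which $G_\tau\in\K^\downarrow$ for some $\tau\ge t$. Define $\Gamma_-$ in the same way with $\tau\le t$. Both sets are closed, because $P_{G_\tau}$ depends continuously on all the parameters. They are disjoint, because $F\notin\K^*$. Since $F\notin\K^\downarrow$, one end of $\Gamma$ is not in $\Gamma_-$ and the other is not in $\Gamma_+$. By connectedness, some point of $\Gamma$ lies in neither set.

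We have thus found an extremal segment $[A,B]$ that does not meet $\K^\downarrow$ and contains a matrix $G_t=RFS$ with $R,S\in SO(3)$. Take $L$ from Lemma 4.1. We claim that $L<0$ on $\K^\downarrow$.

The characteristics fill the plane sector $\ell_1\ge\ell_2\ge\ell_3$, $\sum\ell_i=0$. The compact curve $\mathcal C=\ell([A,B])$ joins the two sides of this sector and avoids its vertex. So it meets every ray of the sector that starts at the vertex. Let $\mathcal U$ be the set of all $G$ with $\det G>0$ such that $s\,\ell(G)\notin\mathcal C$ for $0\le s\le1$. This set is open and contains $\K^\downarrow$. Every $G\in\mathcal U$ satisfies $G\prec G_\tau$ for some $\tau$. Since $[A,B]\subset\cN(L)$, Proposition 2.1 gives $L\le0$ on $\mathcal U$.

Finally, $L$ is affine in each entry of the matrix, so it is a nonconstant harmonic polynomial on $\R^9$. By the maximum principle, $L<0$ on $\mathcal U$. Hence $G\mapsto L(RGS)$ satisfies (\ref{sep}). \hfill$\square$

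\medskip
Theorem 5.1 represents $\K^*$ as an intersection of sets of the form $\{\det>0,\ L\le0\}$. The first part of its proof shows that $\|G\|^3\le K\det G$ on $\K^*$. So we have the following.

\st{Corollary 5.1}{In dimension three, $\K^*$ is the smallest rank-one convex constraint containing $\K$.}

\section{Closed and compact classes}

We first pass to the limit in a single inequality. The argument is standard, cf.\ \cite{GI}, and works for every $n$.

\st{Lemma 6.1}{Let $f_j$ be homeomorphisms of finite distortion in $D$ with $K_{f_j}\le Q\in L^r_{\rm loc}$, $r>n-1$, converging locally uniformly to a homeomorphism $f$. Then $f\in W^{1,1}_{\rm loc}$ and $J_f\ge0$ a.e. For every admissible null Lagrangian $L$, we have $L(f')\le0$ a.e.\ on the set
$$E=\{x\in D:\ L(f_j'(x))\le0\ \text{for all }j\}.$$}

\pf For every closed ball $B\subset D$ we have $\int_BJ_{f_j}\,dm\le|f_j(B)|$ and $\limsup|f_j(B)|\le|f(B)|$. By the H\"older inequality, the $f_j$ are bounded in $W^{1,s}_{\rm loc}$ with $s=nr/(r+1)>n-1$. Hence $f\in W^{1,s}_{\rm loc}$, and the minors of $f_j'$ of order less than $n$ converge weakly in $L^1_{\rm loc}$ to those of $f'$, see \cite{Re} or \cite{IM}.

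Homeomorphisms in $W^{1,s}_{\rm loc}$, $s>n-1$, are differentiable a.e.\ by V\"ais\"al\"a's theorem, see \cite{KRSS}, Section 3. Each $J_{f_j}$ is positive on a set of positive measure, so the $f_j$ are sense-preserving. Therefore $f$ is sense-preserving, and $J_f\ge0$ a.e.

Write $L=L_0-\gamma\det$, where $\gamma>0$ and $L_0$ contains only the lower minors and the constant. Then
$$\int_{E\cap B}L_0(f')\,dm=\lim_{j\to\infty}\int_{E\cap B}L_0(f_j')\,dm\le\gamma\,|f(B)| .$$
Divide by $|B|$ and shrink $B$ to a point $x\in E$ that is a Lebesgue point of $\chi_EL_0(f')$ and a point of differentiability of $f$. We obtain $L_0(f'(x))\le\gamma J_f(x)$. \hfill$\square$

\medskip
Combining Lemma 6.1 with Theorem 5.1, we come to the main results.

\st{Theorem 6.1}{Let $D\subset\R^3$, and let a constraint $\K(x)$ be given for a.e.\ $x\in D$. Let $f_j$ be homeomorphisms of finite distortion in $D$ such that $K_{f_j}\le Q\in L^r_{\rm loc}$, $r>2$, and $f_j'(x)\in\K(x)\cup\{0\}$ a.e. If the $f_j$ converge locally uniformly to a homeomorphism $f$, then $f$ has finite distortion and
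$$f'(x)\in\K(x)^*\cup\{0\}\qquad\text{for a.e. }x\in D .$$}

\pf Outside a single null set we have $J_f(x)\ge0$, and the conclusion of Lemma 6.1 holds for all admissible $L$ with rational coefficients. If $f'(x)\notin\K(x)^*\cup\{0\}$ at such a point, then Theorem 5.1 provides one of these $L$ with $L(f_j'(x))\le0$ for all $j$ and $L(f'(x))>0$. This is a contradiction. \hfill$\square$

\st{Theorem 6.2}{For a constraint $\K$ in dimension three, the following are equivalent:

{\rm(i)} the class $\F_\K$ is closed;

{\rm(ii)} $\K$ is rank-one convex;

{\rm(iii)} $\K=\K^*$;

{\rm(iv)} $\K$ is polyconvex, i.e., it is defined in $\{\det>0\}$ by a family of inequalities $L\le0$ with null Lagrangians $L$.}

\pf Proposition 2.2(a) shows that (i) implies (ii). Proposition 2.1 shows that (ii) implies (iii). By Theorems 6.1 and 5.1, (iii) implies (i) and (iv). Finally, (iv) clearly implies (ii). \hfill$\square$

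\medskip
Quasiconformal self-mappings of $\R^3$ with a common bound on the dilatation that fix two points form a normal family whose limits are homeomorphisms, see \cite{Va}. This gives the first corollary. The second follows by applying Theorem 6.2 to sublevel sets.

\st{Corollary 6.1}{Let $D=\R^3$. The mappings in $\F_\K$ that fix two given points form a compact class whenever $\K$ is rank-one convex.}

\st{Corollary 6.2}{Let $\Phi$ be a continuous function of the characteristic in dimension three, with compact sublevel sets. The dilatation ${\rm ess\,sup}\,\Phi(f')$ is lower semicontinuous on sense-preserving quasiconformal mappings with respect to locally uniform convergence if and only if $\Phi\le\max\{\Phi(A),\Phi(B)\}$ on every rank-one segment $[A,B]$ of matrices with positive determinants.}

\section{The linear dilatation}

For $M\ge1$ define $\kappa(M)$ and $h(M)\ge1$ by
\begin{equation}\label{h}
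\kappa(M)=\max_{c>0}\frac{c(M+c)}{1+Mc^3},\qquad\sqrt{h(M)}+\frac1{\sqrt{h(M)}}=1+\kappa(M).
\end{equation}

\st{Theorem 7.1}{The maximum of $H$ on the hull of the constraint $\K=\{H\le M\}$ in dimension three equals $h(M)$. Moreover, $h_3(M)=h(M)$. This bound is attained by a sequence of piecewise affine homeomorphisms of $\R^3$ with a linear limit.}

\pf For $M=1$ we have $\K^*=\K$ and $h(1)=1$. Let $M>1$. The equation
$$2\,(M/p-p/M)=p^2-p^{-2}$$
has a root $p\in(1,\sqrt M)$, since the left-hand side is the larger one at $p=1$ and the smaller one at $p=\sqrt M$. Put $q=1/p$, $a=M/p$ and $b=p/M$. Then $a>p>q>b$ and $\Lambda=1$. A segment $[A,B]$ of this type has $H(A)=H(B)=M$.

In (\ref{coef}) we now have $z=1$, $\alpha=\beta$ and $\gamma=\delta$. Evaluating the null Lagrangian (\ref{form}) at $\diag(-\lambda_1,\lambda_2,-\lambda_3)$, we see that
\begin{equation}\label{XYZ}
X+Y\le\frac\gamma\alpha\,(1+Z)\qquad\text{on }\cN(L),
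\end{equation}
with equality on $[A,B]$. The positive multiples of $A$ have the singular values $(Mc,c,c)$, $c>0$. For them $X=Mc$, $Y=c^2$ and $Z=Mc^3$. Hence $\gamma/\alpha=\kappa(M)$.

If $\lambda_1\le M\lambda_3$, then $\diag(\lambda_1,\lambda_2,\lambda_3)$ lies on the rank-one segment with the ends $\diag(\lambda_1,\lambda_3,\lambda_3)\prec A$ and $\diag(\lambda_1,\lambda_1,\lambda_3)\prec B$. So $\K\subset\cN(L)$, and therefore $\K^*\subset\cN(L)$. Scale a matrix $G\in\K^*$ so that $\lambda_1\lambda_3=1$. Then
$$Z=\lambda_2,\qquad X+Y=(1+\lambda_2)(\lambda_1+\lambda_3-1),$$
and (\ref{XYZ}) becomes
$$\sqrt{H(G)}+1/\sqrt{H(G)}\le1+\kappa(M).$$
Thus $H\le h(M)$ on $\K^*$, and $h_3(M)\le h(M)$ by Theorem 6.1.

The product $\lambda_1\lambda_3$ equals $M/p^2>1$ at $A$ and $p^2/M<1$ at $B$. So it equals $1$ at some $F\in[A,B]$. The equality in (\ref{XYZ}) gives $H(F)=h(M)$. It remains to apply Proposition 2.2(a). \hfill$\square$

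\st{Corollary 7.1}{Under the hypotheses of Theorem 6.1, let $H(f_j'(x))\le M(x)<\infty$ a.e.\ where $f_j'(x)\ne0$, with $M(x)\ge1$. Then $H(f'(x))\le h(M(x))$ a.e.\ where $f'(x)\ne0$.}

Substituting $c=M^{-1/3}u$ in (\ref{h}) and using $\max_{u>0}u/(1+u^3)=2^{2/3}/3$, we obtain the asymptotics.

\st{Corollary 7.2}{As $M\to\infty$, $\ h_3(M)\sim\dfrac{2^{4/3}}9\,M^{4/3}$.}

\section{On higher dimensions}

Now let $n\ge3$ be arbitrary. We apply the segments of Section 3 repeatedly to triples of singular values.

Fix an invariant rank-one convex set $\cL$. For $x\in\R^n$ put $E(x)=\diag(e^{x_1},\dots,e^{x_n})$ and $s_k(x)=s_k(E(x))$. If every coordinate of $x$ changes by at most $\log2$, then $s_k(x)$ changes by at most $2n$. Given $C\ge0$, we call $x$ {\bf $C$-safe} if $\cL$ contains all $F$ with $s_k(F)\le s_k(x)+C$ for $k=1,\dots,n-1$.

\st{Lemma 8.1}{Let $x_i\ge x_j\ge x_{j'}\ge x_l$, where the indices are distinct, except that $j=j'$ is allowed. Let $x'$ be obtained from $x$ by a transfer from $x_i$ to $x_j$, and let $x''$ be obtained from $x$ by a transfer from $x_{j'}$ to $x_l$. If $x'$ and $x''$ are $(C+2n)$-safe, then $x$ is $C$-safe.}

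\pf Making the second transfer from $x_j$ instead of $x_{j'}$, with the same size, does not increase any $s_k(x'')$. So we may assume that $j=j'$.

Add $C$ to a largest coordinate of $x$ and subtract $C$ from a smallest one. In case of ties, choose $x_i$ for the first and $x_l$ for the second whenever possible. This raises each $s_k(x)$ by exactly $C$. Both transfers remain possible, and each $s_k(x')$ and $s_k(x'')$ grows by at most $C$. Thus we may assume that $C=0$. By Proposition 2.1, we have to prove that $E(x)\in\cL$.

Put $(\lambda_1,\lambda_2,\lambda_3)=(e^{x_i},e^{x_j},e^{x_l})$. If $\lambda_1<4\lambda_2$ or $\lambda_2<4\lambda_3$, then $x$ differs from $x'$ or from $x''$ by at most $\log2$ in each coordinate, and the claim follows. Otherwise $\frac34\lambda_1\le X\le\lambda_1$ and $\frac34\lambda_1\lambda_2\le Y\le\lambda_1\lambda_2$. The formulas (\ref{abt}) with $p^2=2\lambda_1\lambda_2$ and $q^2=\lambda_2\lambda_3/2$ then give
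$$\lambda_1\le a\le2\lambda_1,\qquad\lambda_3/2\le b\le\lambda_3 .$$
Hence, up to rotations, $E(x)$ lies on a rank-one segment at whose ends the three singular values are replaced by $(a,q,q)$ and by $(p,p,b)$, while the others are unchanged.

Up to $\log2$ in each coordinate, the first end corresponds to replacing $x_j$ and $x_l$ by their mean, and the second to replacing $x_i$ and $x_j$ by their mean. These are the transfers of maximal size. So the values of $s_k$ at the ends are at most $s_k(x'')+2n$ and $s_k(x')+2n$, respectively. Both ends belong to $\cL$, and therefore so does $E(x)$. \hfill$\square$

\st{Lemma 8.2}{Suppose that for every $k=1,\dots,n-1$ there is $G^{(k)}\in\cL$ with $s_k(G^{(k)})\ge s_k(F)+2n^4$. Then $F\in\cL$.}

\pf Let $\ell=\ell(F)$. Denote by $u_k=s_k(F)/k$ and $v_k=-s_k(F)/(n-k)$ the means of the first $k$ and of the last $n-k$ coordinates of $\ell$.

First, every $x$ with zero sum and with all coordinates in $[v_k,u_k]$ is $2n^3$-safe. Indeed, put $\tau_m=\min\{m/k,(n-m)/(n-k)\}\ge1/n$. Then $s_m(x)\le\tau_ms_k(F)$. On the other hand, $s_m(G^{(k)})\ge\tau_ms_k(G^{(k)})$, because $s_m$ is concave in $m$ and vanishes at $m=0$ and $m=n$. So the assertion follows from Proposition 2.1.

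Starting from $\ell$, consider two lists of transfers.
\begin{itemize}
\item The upper list has stages $i=2,3,\dots$. Stage $i$ consists of one transfer of size $u_{i-1}-u_i$ from each of the coordinates $1,\dots,i-1$ to the coordinate $i$.
\item The lower list has stages $j=n-1,n-2,\dots$. Stage $j$ consists of one transfer of size $v_{j-1}-v_j$ from the coordinate $j$ to each of the coordinates $j+1,\dots,n$.
\end{itemize}
At every step we perform the next transfer of one of the two lists. We stop when a stage is completed while the current stages satisfy $i=j$. This happens after at most $n^2$ steps.

Before the stop, the next transfers of the two lists satisfy the hypotheses of Lemma 8.1 on the coordinates. Indeed, $u_{i-1}-\ell_i=i(u_{i-1}-u_i)$. So, before each transfer of stage $i$, the giving coordinate equals $u_{i-1}$ and the receiving one is at most $u_{i-1}-2(u_{i-1}-u_i)$. The lower list is symmetric. Finally, if $i<j$, then the current vector satisfies $x_i\ge\ell_i\ge\ell_j\ge x_j$.

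At the stop, the coordinates with indices less than $i$ lie in $[u_i,u_{i-1}]$, the coordinate $i$ lies in $[v_{i-1},u_i]$, and the remaining ones lie in $[v_i,v_{i-1}]$. If the upper stage has been completed, then all coordinates lie in $[v_i,u_i]$. If the lower stage has been completed, then they all lie in $[v_{i-1},u_{i-1}]$. Thus every possible final vector is $2n^3$-safe. By backward induction with Lemma 8.1, the vector $\ell$ is $0$-safe. \hfill$\square$

\st{Theorem 8.1}{Let $\K$ be a constraint in dimension $n\ge3$, and let $m_k=\max_\K s_k$. If the class $\F_\K$ is closed, then
$$\{F:\ s_k(F)\le m_k-2n^4\ \text{for all }k\}\ \subset\ \K\ \subset\ \{F:\ s_k(F)\le m_k\ \text{for all }k\}.$$
The constraint on the right always defines a closed class.}

\pf The first inclusion follows from Proposition 2.2(a) and Lemma 8.2, and the second is trivial. The last assertion is known, see \cite{GI} and \cite{IM}. To derive it from Lemma 6.1, consider
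$$L(G)=\frac nk\,\frac{\langle(\wedge^kG)\xi,\zeta\rangle}{\lambda^k}-e^{nm_k/k}\,\frac{\det G}{\lambda^n}-\frac{n-k}k,$$
where $\xi,\zeta$ are unit $k$-vectors and $\lambda>0$. By Young's inequality, a matrix with $\det G\ge0$ satisfies $\|\wedge^kG\|^{n/k}\le e^{nm_k/k}\det G$ if and only if $L(G)\le0$ for a countable dense set of the parameters $\xi,\zeta,\lambda$. \hfill$\square$

\st{Corollary 8.1}{For every $n\ge3$ there is $c_n>0$ such that
$$c_nM^{2-2/n}\le h_n(M)\le M^{2-2/n}\qquad\text{for all }M\ge1 .$$}

\pf If $H\le M$, then $s_1$ and $s_{n-1}$ are at most $\frac{n-1}n\log M$. So the last assertion of Theorem 8.1 gives the upper bound, which is contained in \cite{GI}.

For the lower bound we may assume that $\mu=\log M-1-4n^4>0$. Let $\cL$ be the smallest rank-one convex set containing $U=\{H<M\}$. It is invariant. The diagonal matrix with $k$ entries $M/e$ and $n-k$ entries $1$ belongs to $U$ and has $s_k=\frac{k(n-k)}n(\log M-1)$. Take $F$ with $\ell_i(F)=(n+1-2i)\mu/n$, so that $s_k(F)=\frac{k(n-k)}n\mu$. Since $k(n-k)/n\ge1/2$, Lemma 8.2 gives $F\in\cL$. We have $H(F)=e^{(2-2/n)\mu}$, and Proposition 2.2(b) completes the proof. \hfill$\square$

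\section{Some examples}

{\bf Example 1.} The failure of the bound $\sqrt2\,M$ conjectured in \cite{HM} can be checked by hand. Take a segment of type $(100,\,34,\,1,\,0.34)$. Both of its ends have the linear dilatation $100$. For $F=G_{2/3}$, Lemma 3.1 gives
$$3P_F(z)=2(z-100)(z^2-1)+(z-0.34)(z^2-1156).$$
This polynomial is negative at $z=72$ and at $z=0.48$. Hence $\lambda_1(F)>72$ and $\lambda_3(F)<0.48$, so that $H(F)>150$. By Proposition 2.2(a), the mapping $x\mapsto Fx$ is a uniform limit of homeomorphisms with $H=100$ a.e. The exact bound from (\ref{h}) is $h_3(100)\approx152.2$.

\medskip
\noindent{\bf Example 2.} The hull in Theorem 6.1 cannot be made smaller. Let $\K=\K^\downarrow$, as is the case for a bound on any dilatation that is nondecreasing in $s_1$ and $s_2$. By Proposition 2.2(a), every linear mapping with its matrix in $\K^*$ is then a uniform limit of piecewise affine mappings from $\F_\K$ whose derivatives take at most two values. For an arbitrary constraint, Corollary 5.1 and Theorem 6.2 show that $\K^*$ is the smallest constraint that contains $\K$ and defines a closed class.

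\end{document}
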